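# A Sampling Local Lemma for Shallow Quantum Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time classical algorithm that samples, to inverse-polynomial error, the output of any peaked constant-depth quantum circuit with arbitrary connectivity. The best previous running time was $n^{O(\log n)}$. A global peak is not needed: it suffices that all but $O(\log n)$ output bits satisfy
$$288\,p\,(D+1)^4\le 1,$$
where $p$ is the probability that the bit equals $1$ and $D$ is the dependency degree. The algorithm extends to adaptive single-qubit measurements under a stronger condition of the same type. It also samples the syndromes of quantum LDPC codes of large distance under arbitrary local noise, coherent or not, below a constant strength.

We start from the $2$-tree expansion of Liu, Wang, Yin, Zhang, and Zhou. Their recursion divides by conditional probabilities, which in our setting can be arbitrarily small. We instead read the expansion as a linear system and solve it by least squares.

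## 1. Introduction

Constant-depth quantum circuits are among the simplest devices expected to outperform classical computers. Each output qubit is influenced by boundedly many gates, so the joint law of a few output bits is easy to compute. Nevertheless, sampling all the bits is classically hard under complexity-theoretic assumptions, both exactly [TD04] and approximately [BHS+18].

A circuit on $n$ qubits is *peaked* if some output string has probability at least $1/\mathrm{poly}(n)$. Peaked circuits have been proposed as a route to verifiable quantum advantage [AZ24]. Two simulation tasks are relevant to them: *estimating* an output probability to inverse-polynomial additive error, and *sampling* the output to inverse-polynomial error in total variation.

At constant depth, estimation is now understood. Bravyi, Gosset, and Movassagh [BGM21] solved it in polynomial time on two-dimensional grids, and Coble and Coudron [CC21] in quasipolynomial time in three dimensions. Recently, Coudron, Gullans, Nelson, Rajakumar, and Tan [CGN+26] reached polynomial time for arbitrary connectivity.

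For sampling, the best bounds we know of are those of Bravyi, Gosset, and Liu [BGL24]. They sample peaked constant-depth circuits in polynomial time on two-dimensional grids, in time $n^{O(\log\log n)}$ on grids of higher dimension, and in time $n^{O(\log n)}$ in general. Additive estimates do not by themselves close this gap. For example, $n$ independent bits of mean $(\ln n)/n$ have a peaked law, yet almost all of its mass lies on strings of probability $n^{-\Theta(\log n)}$. This leaves the following question.

> *Can every peaked constant-depth quantum circuit be sampled classically in polynomial time?*

### 1.1 Our Results

The answer is yes. We derive it from a local lemma for general quantum states, which needs some notation.

Let $\rho$ be a state, possibly mixed, on qubits $V=[n]$. Let $\rho_A$ be its reduced state on $A\subseteq V$. A graph $G$ on $V$ is a *dependency graph of order $K$* for $\rho$ if
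$$\rho_{A\cup B}=\rho_A\otimes\rho_B\tag{1}$$
whenever $A$ and $B$ are disjoint, no edge joins them, and $|A|\le K$. The parameters are:

- the *dependency degree* $D\ge1$, an upper bound on the degrees of $G$;
- the *excitation probabilities* $p_v=\langle1|\rho_v|1\rangle$.

A *strategy* measures the qubits in the order $1,\dots,n$, each in an orthonormal basis that may depend on the earlier outcomes. The *standard strategy* always uses the basis $|0\rangle,|1\rangle$. We write $\mu$ for the law of the outcomes and $I$ for the input size (Section 2.3). Throughout, $n\ge2$ and $0<\varepsilon<1$.

**Assumption 1.1 (Marginal Oracle).** The graph $G$ is given, and an oracle returns the matrix $\rho_A$ for any $A$ with $|A|\le K$.

**Condition 1.2 (Light Qubits).** A qubit $v$ is *light* if
$$288\,p_v(D+1)^4\le1\quad\text{(standard strategy)},\qquad 432\sqrt{p_v}\,(D+1)^4\le1\quad\text{(other strategies)}.$$
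The remaining qubits are *heavy*, and $h$ denotes their number.

**Theorem 1.3 (Sampling local lemma).** *Put*
$$\Gamma=\big(432(D+1)^4\big)^h,\qquad L=\lceil\log_2(3n\Gamma/\varepsilon)\rceil,\qquad K=(D+1)L.$$
*Suppose that $G$ is a dependency graph of order $K$ for $\rho$ and that Assumption 1.1 holds. Then there is a distribution $\widehat\mu$ with $d_{\mathrm{TV}}(\widehat\mu,\mu)\le\varepsilon$ such that a classical algorithm can sample from $\widehat\mu$, and compute any value $\widehat\mu(x)$, in worst-case time $2^{O(K)}\mathrm{poly}(I)$.*

For fixed $D$ and $h=O(\log n)$ the time is polynomial. Diagonal states are allowed, so the theorem also covers classical random bits with a dependency graph.

**Theorem 1.4 (Shallow circuits).** *Let $U$ be a circuit of depth $d\ge1$ on $n$ qubits, with one- and two-qubit gates and arbitrary connectivity. Let $\rho=U|0^n\rangle\langle0^n|U^\dagger$. A classical algorithm samples within total variation distance $\varepsilon$ of $\mu$, with the following running times.*

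1. *(Peaked circuits.) For every strategy, the time is at most*
$$\left(\frac n{\gamma\varepsilon}\right)^{2^{O(d)}}\mathrm{poly}(I),\qquad\text{where }\gamma=\max_x|\langle x|U|0^n\rangle|^2.$$
*The algorithm is given neither $\gamma$ nor the maximizing string.*

2. *(Locally peaked circuits.) If $\min(p_v,1-p_v)\le2^{-8d-9}$ for all $v$, the time for the standard strategy is at most $(n/\varepsilon)^{O(8^d)}\mathrm{poly}(I)$. With $2^{-16d-18}$ in place of $2^{-8d-9}$, this holds for every strategy.*

Part 1 answers the question above. Part 2 goes beyond peaked circuits: a constant fraction of the bits may differ from their likely values, and $\gamma$ may be exponentially small in $n$. Appendix A shows that the threshold in part 2 must decay exponentially in $d$, unless all constant-depth circuits can be sampled in polynomial time.

Our last result concerns error correction. A stabilizer code is *$k$-LDPC* if each check acts on at most $k$ qubits and each qubit lies in at most $k$ checks.

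**Theorem 1.5 (Syndromes under general noise).** *For all $k,d\ge1$ there are $\eta,C>0$ with the following property. Take a $k$-LDPC stabilizer code with $n$ checks and distance at least $C\log_2(n/\varepsilon)$. Let $\mathcal N$ be a depth-$d$ circuit of one- and two-qubit channels, each within $\eta$ of the identity in diamond norm. Then a classical algorithm running in time $(n/\varepsilon)^C\mathrm{poly}(I)$ samples the syndrome of $\mathcal N(\sigma)$ within total variation distance $\varepsilon$, for every code state $\sigma$.*

### 1.2 Technical Overview

We sample one bit at a time, so we need the conditional law of the $j$th outcome given the earlier ones. It suffices to approximate this law on average over those outcomes.

#### 1.2.1 The 2-Tree Expansion

To count solutions of constraint satisfaction problems, Liu, Wang, Yin, Zhang, and Zhou [LWY+26] regroup inclusion–exclusion by $2$-trees. These are independent sets of $G$ that are connected in $G^2$. Only constraints at distance two from the current tree are expanded, and the tree's remaining neighbors are left intact. Every vertex of the tree then contributes a small factor, and distant constraints split off exactly.

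We apply this regrouping to the channels that reset one qubit to $|0\rangle$. The result is an identity
$$\rho_A=\sum_T\nu_T\otimes\rho_{A\setminus N(T)},$$
where $\nu_T$ acts on a neighborhood $N(T)$ of $T$ and is exponentially small in $|T|$. The $2$-trees are what make Condition 1.2 polynomial in $D$. An expansion over connected sets guarantees only one small factor per $D+1$ qubits.

#### 1.2.2 Removing the Denominators

Evaluating the identity at the observed outcomes gives linear equations among the probabilities $Z_A$ of those outcomes on the sets $A$. In [LWY+26], such equations are divided through to give a contracting recursion for ratios. This works because their conditioning event is always that no constraint is violated, and the local lemma keeps each ratio near one.

We must condition on rare outcomes as well. A ratio $Z_A/Z_{A\setminus\{v\}}$ may then be tiny, or zero. We therefore keep the equations linear. For two solutions $y$ and $z$, we expand the determinant $y_Az_B-z_Ay_B$, always at a qubit that lies in just one of $A$ and $B$. A term vanishes once its two sets agree. The sets can stay apart only through new $2$-trees, and each of these costs a small factor. Thus solutions of moderate growth are nearly proportional.

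#### 1.2.3 Least Squares

For typical outcomes, the true probabilities have moderate growth and nearly solve the truncated equations. We encode both properties in one quadratic form and minimize it. The minimizer does at least as well as the true vector, so the determinant bound forces it to give nearly the correct conditional probability.

### 1.3 Related Work

#### 1.3.1 Counting and Sampling Local Lemmas

The notion of a $2$-tree is due to Alon [Alo91]. Our Algorithm 1 is a truncated form of the canonical construction in [LWY+26]. The samplers in [LWY+26, Ach26, JMP26] work with underlying independent variables, which a quantum state does not supply.

Recovering a marginal from linear constraints attached to a coupling is an idea of Moitra [Moi19], developed further by Wang and Yin [WY24]. Our two-copy argument is an algebraic relative of these couplings and of disagreement percolation [BM94]. Linear equations among partition functions with deleted sites are classical for polymer models [GK71].

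#### 1.3.2 Classical Simulation of Quantum Systems

Inclusion–exclusion over slices of a grid appears in [CC21], and [BGL24] uses it with slices reset to $|0\rangle$. Our bound on the number of heavy qubits in a peaked circuit also follows an argument in [BGL24].

Cluster expansions give samplers for high-temperature Gibbs states [YL23] and for noisy circuits [NRY+26]. They approximate marginals for all outcomes, whereas we need accuracy only for typical ones. Atallah et al. [AGJ+22] simulate certain weakly entangled pure states under restricted measurements.

#### 1.3.3 Coherent Noise

Bravyi, Englbrecht, König, and Peard [BEKP18] simulate storage in the surface code under $Z$-rotations using free fermions. More general noise has been studied numerically with tensor networks [DP17]. Error-correction thresholds for coherent noise were proved recently [HZX+26, TK26]. We know of no earlier polynomial-time sampler in the generality of Theorem 1.5.

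## 2. Preliminaries and Notation

### 2.1 States and Measurements

We write $\|\cdot\|_1$ for the trace norm, and set $[0]=\varnothing$ and $\rho_\varnothing=1$. A strategy assigns to each string $x_1\cdots x_u$ a rank-one projector $M_u(x_1\cdots x_u)$ on qubit $u$. The two values of $x_u$ give orthogonal projectors.

For $x\in\{0,1\}^j$ and a Hermitian operator $O$ on $S\subseteq[j]$, define the real number
$$\langle O\rangle_x=\operatorname{Tr}\Big(O\bigotimes_{u\in S}M_u(x_1\cdots x_u)\Big).$$
This is multiplicative over tensor products. The law of the first $j$ outcomes is $\mu_j(x)=\langle\rho_{[j]}\rangle_x$.

Two strings that first differ at $u$ give orthogonal projectors at $u$. Hence the $2^j$ product projectors on $[j]$ are mutually orthogonal, and every Hermitian $O$ on $[j]$ satisfies
$$\sum_{x\in\{0,1\}^j}|\langle O\rangle_x|\le\|O\|_1.\tag{2}$$

### 2.2 Dependency Graph and Weights

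Sections 3 and 4 assume the hypotheses of Theorem 1.3. All distances are taken in $G$, and the distance to the empty set is infinite. Put
$$b=(D+1)^2,\qquad\delta=(12b)^{-2}.$$
A ball of radius two contains at most $b$ qubits.

For the standard strategy, we replace $\rho$ by its diagonal part. This preserves (1), the numbers $p_v$, and the law $\mu$. The new marginals are the diagonal parts of the old ones. In this case set $\delta_v=2p_v$. For other strategies set $\delta_v=3\sqrt{p_v}$.

In both cases $\delta_v\le3$, and $\delta_v\le\delta$ when $v$ is light. Define
$$w(S)=(3/\delta)^{\#\{\text{heavy qubits in }S\}}.$$
This weight is at least one, is multiplicative over disjoint unions, and satisfies $w(V)=\Gamma$. Moreover,
$$\prod_{u\in T}\delta_u\le\delta^{|T|}w(S)\qquad\text{for }T\subseteq S.\tag{3}$$

### 2.3 Computational Model

Gates, channels, projectors and oracle answers have entries in $\mathbb Q(i)$. Arithmetic is exact and is charged by bit cost. The parameter $I$ bounds the input length, the bit length of each such entry, and the time to compute one projector of the strategy. Random choices use fair bits.

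## 3. Two-Tree Expansion of a Quantum State

### 3.1 Reset Channels

For a qubit $u$, define
$$\mathcal R_u(O)=|0\rangle\langle0|_u\otimes\operatorname{Tr}_uO,\qquad\mathcal E_u=\mathrm{id}-\mathcal R_u.$$
Maps on different qubits commute. We write $\mathcal R_S$ and $\mathcal E_S$ for their products over $u\in S$. The map $\mathcal E_u$ takes the place of the indicator of a violated constraint.

**Lemma 3.1.** *If $T\subseteq B\subseteq V$ and $T$ is independent in $G$, then $\|\mathcal E_T(\rho_B)\|_1\le\prod_{u\in T}\delta_u$.*

*Proof.* Let $\Pi_0=|0\rangle\langle0|$, $\Pi_1=|1\rangle\langle1|$ and $J=|0\rangle\langle1|$ act on $u$. Since $\mathcal R_u(O)=\Pi_0O\Pi_0+JOJ^\dagger$, we have
$$\mathcal E_u(O)=\Pi_1O+\Pi_0O\Pi_1-JOJ^\dagger.$$
Thus $\mathcal E_T(\rho_B)$ is a sum of $3^{|T|}$ terms $\pm X\rho_BY^\dagger$. Here $X=\bigotimes_{u\in T}X_u$ and $Y=\bigotimes_{u\in T}Y_u$, and each pair $(X_u,Y_u)$ is $(\Pi_1,\mathbb 1)$, $(\Pi_0,\Pi_1)$ or $(J,J)$.

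Applying (1) to one qubit at a time gives $\rho_T=\bigotimes_{u\in T}\rho_u$. By the Cauchy–Schwarz inequality for Schatten norms,
$$\|X\rho_BY^\dagger\|_1\le\|X\rho_B^{1/2}\|_2\,\|Y\rho_B^{1/2}\|_2=\prod_{u\in T}\sqrt{\operatorname{Tr}(X_u^\dagger X_u\rho_u)\operatorname{Tr}(Y_u^\dagger Y_u\rho_u)}.$$
In each factor, one trace equals $p_u$ and the other is at most one. Summing over the terms gives the bound $\prod_u3\sqrt{p_u}$.

For the standard strategy, $\rho_B$ is diagonal. Each $\mathcal E_u$ preserves diagonal operators and acts on them by $O\mapsto\Pi_1O\Pi_1-JOJ^\dagger$. The same calculation now has two choices per qubit, each contributing $p_u$. ∎

### 3.2 Canonical 2-Tree Exploration

Fix $v\in A\subseteq V$ and an integer $0\le\ell\le L$. The following procedure branches at every examined qubit. A *run* is a sequence of decisions that leads to termination.

> **Algorithm 1: $\mathsf{Explore}(A,v,\ell)$.**
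>
> 1. Set $T=R=\varnothing$ and $u=v$.
> 2. Examine $u$: either *accept* it and add it to $T$, or *reject* it and add it to $R$.
> 3. If $|T|=\ell+1$, stop. The run is *aborted*.
> 4. If some qubit of $A\setminus R$ is at distance exactly two from $T$, let $u$ be the least one and go to step 2. Otherwise stop. The run is *complete*.

No qubit is examined twice, so a run is determined by its final set $T$. A nonempty $T$ is a $2$-tree containing $v$.

Let $\mathfrak T(A,v,\ell)$ be the family of final sets of complete runs. It contains $\varnothing$, which arises from rejecting $v$. For $T$ in this family, let $R(T)$ be the rejected set, and put
$$F(T)=\{u\in A\setminus R(T):\operatorname{dist}(u,T)=1\},\qquad N(T)=T\cup R(T)\cup F(T).$$
Then $N(\varnothing)=\{v\}$. For nonempty $T$, all of $N(T)$ lies within distance two of $T$.

**Lemma 3.2.** *For $T\in\mathfrak T(A,v,\ell)$, we have $|T\cup F(T)|\le K$, and no edge joins $T\cup F(T)$ to $A\setminus N(T)$. The number of aborted runs is at most $(4b)^\ell$.*

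*Proof.* First, $|T\cup F(T)|\le(D+1)\ell\le K$. A qubit of $A\setminus N(T)$ was not rejected, and by definition it is not at distance zero or one from $T$. It is not at distance two because the run is complete. Its distance is therefore at least three, so it has no neighbor in $T\cup F(T)$.

An aborted run examines only qubits within distance two of its $\ell+1$ accepted qubits. So it makes at most $b(\ell+1)$ decisions. It begins and ends with an acceptance, and is determined by the positions of the $\ell$ acceptances after the first. The number of such runs is at most
$$\binom{b(\ell+1)}\ell\le b^\ell\,\frac{(\ell+1)^\ell}{\ell!}\le(\mathrm eb)^\ell.\qquad∎$$

### 3.3 The Expansion

For $T\in\mathfrak T(A,v,\ell)$, define a Hermitian operator on $N(T)$ by
$$\nu_T=|0\rangle\langle0|^{\otimes R(T)}\otimes\mathcal E_T\big(\rho_{T\cup F(T)}\big).$$
Its dependence on $A$ and $v$ is left implicit.

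**Lemma 3.3 (Truncated 2-tree expansion).** *We have*
$$\rho_A=\sum_{T\in\mathfrak T(A,v,\ell)}\nu_T\otimes\rho_{A\setminus N(T)}+\Xi(A,v,\ell),\tag{4}$$
*where*
$$\|\nu_T\|_1\le\delta^{|T|}w(N(T)),\qquad\|\Xi(A,v,\ell)\|_1\le(4b)^\ell\,\delta^{\ell+1}w(A).\tag{5}$$

*Proof.* Each time Algorithm 1 examines a qubit $u$, insert $\mathrm{id}=\mathcal E_u+\mathcal R_u$. Assign the first summand to acceptance and the second to rejection. Summing over the leaves of the decision tree gives
$$\rho_A=\sum_{\text{runs}}\mathcal E_T\mathcal R_R(\rho_A)=\sum_{\text{runs}}|0\rangle\langle0|^{\otimes R}\otimes\mathcal E_T(\rho_{A\setminus R}).$$
For a complete run, Lemma 3.2 and (1) give $\rho_{A\setminus R}=\rho_{T\cup F(T)}\otimes\rho_{A\setminus N(T)}$. Its term is therefore $\nu_T\otimes\rho_{A\setminus N(T)}$. Let $\Xi$ be the sum of the terms of aborted runs. This proves (4).

The set $T$ is independent in every run. Lemma 3.1 and (3) give the bound on $\nu_T$, and they bound each aborted term by $\delta^{\ell+1}w(A)$. Lemma 3.2 bounds the number of these terms. ∎

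## 4. Approximate Sampling

### 4.1 Conditional Marginal Estimation

Fix $j\in[n]$. For $x\in\{0,1\}^{j-1}$ with $\mu_{j-1}(x)>0$, we want to estimate
$$q_j(x)=\frac{\mu_j(x0)}{\mu_{j-1}(x)}.$$
In this section $\langle\cdot\rangle$ stands for $\langle\cdot\rangle_{x0}$. Put $V_0=[j]$ and $V_1=[j-1]$.

*The comparison tree.* Each node $\pi$ carries two *sides* $(A_i,\alpha_i,t_i)$, for $i\in\{0,1\}$. Here $A_i\subseteq V_i$, $\alpha_i$ is a Hermitian operator on $V_i\setminus A_i$, and $t_i\ge0$ is an integer. The *cost* of the node is $t_0+t_1$. The root has sides $(V_i,1,0)$.

A node with $A_0=A_1$ is a leaf. At any other node, let $v$ be the least element of $A_0\triangle A_1$. Call the side $i$ with $v\in A_i$ *active*, and put $\ell=L-t_0-t_1$. There is one child for each $T\in\mathfrak T(A_i,v,\ell)$. In that child the active side becomes
$$\big(A_i\setminus N(T),\ \alpha_i\otimes\nu_T,\ t_i+|T|\big),$$
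and the other side is unchanged.

Costs never exceed $L$, and every step removes a qubit, so the tree is finite. It does not depend on $x$.

*The quadratic form.* Introduce one real variable $z_A$ for each set $A$ that occurs in the tree. The same variable is used for every occurrence of $A$, on either side. For an internal node $\pi$ with active side $i$, define
$$\operatorname{res}_\pi(z)=\langle\alpha_i\rangle\Big(z_{A_i}-\sum_{T\in\mathfrak T(A_i,v,\ell)}\langle\nu_T\rangle\,z_{A_i\setminus N(T)}\Big),\qquad\operatorname{val}_\pi(z)=\langle\alpha_{1-i}\rangle\,z_{A_{1-i}}.$$
The first form measures how far $z$ is from obeying the truncated expansion. The second measures the size of $z$ on the other side. We attach to them the positive rational scales
$$f_\pi=(4b)^\ell\,\delta^{t_i+\ell+1},\qquad g_\pi=\delta^{t_{1-i}},$$
and define a seminorm by
$$\|z\|_x^2=\sum_{\pi\text{ internal}}\left(\frac{g_\pi}{f_\pi}\operatorname{res}_\pi(z)^2+\frac{f_\pi}{g_\pi}\operatorname{val}_\pi(z)^2\right).\tag{6}$$

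> **Algorithm 2: $\mathsf{Estimate}(j,x)$.**
>
> 1. Build the comparison tree and the coefficients of (6).
> 2. By a fixed deterministic rule, find $z^*$ minimizing $\|z\|_x^2$ subject to $z_{[j-1]}=1$.
> 3. Return the point $\widehat q_j(x)$ of $[0,1]$ nearest to $z^*_{[j]}$.

A least-squares problem always has a minimizer. Hence $\widehat q_j(x)$ is defined for every $x$, including strings of probability zero.

**Lemma 4.1 (Efficiency of the estimator).** *Algorithm 2 runs in time $2^{O(K)}\mathrm{poly}(I)$ and queries only sets of size at most $K$.*

**Lemma 4.2 (Accuracy of the estimator).** *For every $j\in[n]$,*
$$\mathbb E_{x\sim\mu_{j-1}}\big|\widehat q_j(x)-q_j(x)\big|\le2\Gamma\,2^{-L}.$$

We prove these lemmas in Sections 4.3 and 4.4.

### 4.2 Proof of Theorem 1.3 (Sampling Local Lemma)

Compute $h$, and then $L$, from the one-qubit marginals. Round $\widehat q_j(x)$ down to a multiple $\widetilde q_j(x)$ of $2^{-L}$. For $j=1,\dots,n$, use $L$ fair bits to set $x_j=0$ with probability $\widetilde q_j(x_1\cdots x_{j-1})$.

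Let $\widehat\mu$ be the law of the output. Each value $\widehat\mu(x)$ is a product of $n$ numbers of the form $\widetilde q_j$ or $1-\widetilde q_j$. So Lemma 4.1 gives the time bound for both sampling and evaluation.

Couple this process with the exact sequential sampler for $\mu$, using an optimal coupling of the next bit while the two histories agree. The probability that both histories equal a given $x\in\{0,1\}^{j-1}$ is at most $\mu_{j-1}(x)$. By Lemma 4.2, the first disagreement occurs at step $j$ with probability at most $(2\Gamma+1)2^{-L}$. Therefore
$$d_{\mathrm{TV}}(\widehat\mu,\mu)\le3n\Gamma\,2^{-L}\le\varepsilon.\qquad∎$$

### 4.3 Efficiency of the Estimator

**Lemma 4.3 (Size of the comparison tree).** *There are at most $(6b)^{t+1}$ nodes of cost $t$, and each has depth at most $2bt+1$.*

*Proof.* Fix a node of cost $t$, and concatenate the decisions of all runs on the path leading to it. This string has exactly $t$ acceptances. It determines the node, since we can replay it from the root.

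Let $S$ consist of $j$ and all qubits within distance two of a qubit accepted along the path. Then $|S|\le bt+1$. We claim that $[j]\setminus A_0$ and $[j]\setminus A_1$ are contained in $S$ all along the path. This holds at the root. A step with $T=\varnothing$ removes only $v$, which is already missing from the other side. A step with $T\ne\varnothing$ removes $N(T)\subseteq S$. The claim follows by induction.

An examined qubit is removed from the active side in the same step. So only qubits of $S$ are examined, each at most once per side, and $j$ is examined only on side $0$. The string therefore has length at most $2bt+1$, which also bounds the depth. The number of possible strings is at most
$$\sum_{m=t}^{2bt+1}\binom mt=\binom{2bt+2}{t+1}\le(2\mathrm eb)^{t+1}.\qquad∎$$

*Proof of Lemma 4.1.* The tree has at most $2(6b)^{L+1}=2^{O(K)}$ nodes. We list the children of a node by following all runs of Algorithm 1, of which at most $(4b)^L$ are aborted.

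The number $\langle\nu_T\rangle$ is the product of $\langle\mathcal E_T(\rho_{T\cup F(T)})\rangle$ and at most $bL$ factors $\langle0|M_u|0\rangle$. By Lemma 3.2, it is computed from one marginal on at most $K$ qubits. Each $\langle\alpha_i\rangle$ is a product of at most $2bL+1$ such numbers, so the operators $\alpha_i$ need never be stored.

Since $bL\le K^2$, all coefficients of (6) are rationals computable in time $2^{O(K)}\mathrm{poly}(I)$. After substituting $z_{[j-1]}=1$, solve the normal equations by exact Gaussian elimination, setting free variables to zero. This takes time polynomial in the bit size of the system. ∎

### 4.4 Accuracy of the Estimator

We first show that any two vectors of small seminorm nearly agree on the ratio we want. This step is purely algebraic.

**Lemma 4.4 (Determinant bound).** *For every $x$ and all real vectors $y,z$,*
$$\big|y_{[j]}z_{[j-1]}-z_{[j]}y_{[j-1]}\big|\le\|y\|_x\,\|z\|_x.$$

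*Proof.* For each node put
$$W_\pi=\langle\alpha_0\rangle\langle\alpha_1\rangle\,\big(y_{A_0}z_{A_1}-z_{A_0}y_{A_1}\big).$$
At the root this is the determinant in the statement. At a leaf it is zero.

Let $\pi$ be internal, with active side $i$. Since $\langle\alpha_i\otimes\nu_T\rangle=\langle\alpha_i\rangle\langle\nu_T\rangle$, we have
$$W_\pi-\sum_{\pi'\text{ child of }\pi}W_{\pi'}=(-1)^i\big(\operatorname{res}_\pi(y)\operatorname{val}_\pi(z)-\operatorname{res}_\pi(z)\operatorname{val}_\pi(y)\big).$$
Summed over all internal nodes, the left side telescopes to $W_{\mathrm{root}}$. With $\lambda_\pi=\sqrt{g_\pi/f_\pi}$, this gives
$$|W_{\mathrm{root}}|\le\sum_{\pi\text{ internal}}\left(\lambda_\pi|\operatorname{res}_\pi(y)|\cdot\frac{|\operatorname{val}_\pi(z)|}{\lambda_\pi}+\frac{|\operatorname{val}_\pi(y)|}{\lambda_\pi}\cdot\lambda_\pi|\operatorname{res}_\pi(z)|\right).$$
By Cauchy–Schwarz, the right side is at most $\|y\|_x\|z\|_x$. ∎

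Next we show that the true vector has small seminorm on average. Define $Z^x$ by $Z^x_A=\langle\rho_A\rangle_{x0}$.

**Lemma 4.5 (Average seminorm).** $\displaystyle\sum_{x\in\{0,1\}^{j-1}}\|Z^x\|_x\le2\Gamma\,2^{-L}.$

*Proof.* By (5) and induction from the root, both sides of every node satisfy
$$\|\alpha_i\|_1\le\delta^{t_i}\,w(V_i\setminus A_i).$$
At an internal node with active side $i$, identity (4) gives
$$\operatorname{res}_\pi(Z^x)=\big\langle\alpha_i\otimes\Xi(A_i,v,\ell)\big\rangle_{x0},\qquad\operatorname{val}_\pi(Z^x)=\big\langle\alpha_{1-i}\otimes\rho_{A_{1-i}}\big\rangle_{x0}.$$
These two operators do not depend on $x$. They act on all of $V_i$ and all of $V_{1-i}$, respectively. By (5) and the properties of $w$, their trace norms are at most $\Gamma f_\pi$ and $\Gamma g_\pi$. Inequality (2), applied on $[j]$ or on $[j-1]$, yields
$$\sum_x|\operatorname{res}_\pi(Z^x)|\le\Gamma f_\pi,\qquad\sum_x|\operatorname{val}_\pi(Z^x)|\le\Gamma g_\pi.$$
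Bounding the Euclidean norm in (6) by the sum of absolute values, we obtain
$$\sum_x\|Z^x\|_x\le2\Gamma\sum_{\pi\text{ internal}}\sqrt{f_\pi g_\pi}.$$

A node of cost $L-\ell$ has $f_\pi g_\pi=(4b)^\ell\delta^{L+1}$. By Lemma 4.3 and $\sqrt\delta=1/(12b)$,
$$\sum_{\pi\text{ internal}}\sqrt{f_\pi g_\pi}\le\sum_{\ell=0}^L\frac{(6b)^{L-\ell+1}(2\sqrt b)^\ell}{(12b)^{L+1}}=2^{-L-1}\sum_{\ell=0}^L(3\sqrt b)^{-\ell}\le2^{-L}.\qquad∎$$

*Proof of Lemma 4.2.* Suppose $\mu_{j-1}(x)>0$, and put $y=Z^x/\mu_{j-1}(x)$. Then $y_{[j-1]}=1$ and $y_{[j]}=q_j(x)$. In particular $y$ is feasible in Algorithm 2, so $\|z^*\|_x\le\|y\|_x$. Lemma 4.4 gives
$$|q_j(x)-z^*_{[j]}|\le\|y\|_x^2.$$
Moving to the nearest point of $[0,1]$ does not increase the error, and it makes the error at most one. Hence
$$|q_j(x)-\widehat q_j(x)|\le\min\{1,\|y\|_x^2\}\le\|y\|_x=\frac{\|Z^x\|_x}{\mu_{j-1}(x)}.$$
Multiply by $\mu_{j-1}(x)$, sum over $x$, and apply Lemma 4.5. ∎

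## 5. Shallow Circuits and Noisy Codes

The *light cone* of a set of output qubits is found by going backward through the layers of the circuit. At each layer, add the qubits of every gate that touches the current set. At depth $d$, the cone of one qubit has size at most $2^d$, and each qubit lies in at most $2^d$ such cones.

### 5.1 Proof of Theorem 1.4 (Shallow Circuits)

Join two qubits when their light cones intersect. The input is a product state, so this is a dependency graph of every order, and we may take $D+1=4^d$. A marginal on at most $K$ qubits is computed by simulating its cone, in time $2^{O(2^dK)}\mathrm{poly}(I)$.

Apply a Pauli $X$ to each output qubit with $p_v>1/2$, so that $p_v\le1/2$ for all $v$. This changes neither the graph nor $\gamma$. For the standard strategy, undo these flips on the sample. For other strategies, conjugate the measurement projectors by the same flips.

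Theorem 1.3 now gives a sampler with error at most $\varepsilon$ and running time
$$2^{O(8^dL)}\,\mathrm{poly}(I),\qquad L=O\big(\log(n/\varepsilon)+dh\big).\tag{7}$$

Since $288$ and $432$ are less than $2^9$, the hypotheses of part 2 make every qubit light. Then $h=0$, and (7) proves part 2.

For part 1, every heavy qubit has $p_v>2^{-16d-18}$, whichever strategy is used. The heavy qubits contain an independent set $S$ with $|S|\ge h/4^d$. The standard-basis outcomes on $S$ are independent, and each takes either value with probability at most $1-p_v$. Therefore
$$\gamma\le\prod_{v\in S}(1-p_v)\le\exp\big(-2^{-18d-18}h\big).$$
Thus $h\le2^{18d+18}\ln(1/\gamma)$, and (7) proves part 1. ∎

### 5.2 Proof of Theorem 1.5 (Syndromes under General Noise)

Let $S_1,\dots,S_n$ be the checks and $\Delta$ the distance. Thus a Pauli operator of weight less than $\Delta$ that commutes with every check is proportional to a stabilizer. For $A\subseteq[n]$ and $x_A\in\{0,1\}^A$, put
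$$O_A=\mathcal N^\dagger\Big(\prod_{v\in A}\frac{\mathbb 1+(-1)^{x_v}S_v}2\Big).$$
The syndrome equals $x_A$ on $A$ with probability $\operatorname{Tr}(\sigma O_A)$. We apply Theorem 1.3, with the standard strategy, to the diagonal state that represents the law of the syndrome.

*Parameters.* Put $s=2^dk$. Let $\Lambda(v)$ be the light cone of the support of $S_v$, and let $\Lambda(A)=\bigcup_{v\in A}\Lambda(v)$. Then $|\Lambda(v)|\le s$, and each physical qubit lies in at most $s$ of these cones. Join $u$ and $v$ if their cones intersect or if some check meets both cones. The degrees are at most $D=2s^2k^2$.

At most $ds$ channels influence the outcome of one check. Replacing them by the identity, one at a time, gives $p_v\le ds\eta$. Choose
$$\eta=\frac1{288\,ds\,(D+1)^4}.$$
Then $h=0$ and $L\le4\log_2(n/\varepsilon)$. For $C\ge5s(D+1)$, the distance hypothesis gives $sK<\Delta$.

*Independence.* We use the standard argument for separated correctable regions (compare [BPT10]). Let $A,B$ be disjoint and nonadjacent, with $|A|\le K$. Adjoints of channels are unital, so $O_A$ and $O_B$ are supported on $\Lambda(A)$ and $\Lambda(B)$. These cones are disjoint, so $O_{A\cup B}=O_AO_B$.

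Expand $O_A$ in Hermitian Pauli operators $P$ supported on $\Lambda(A)$. Each has weight at most $sK<\Delta$. There are two cases.

- Some check $S_v$ anticommutes with $P$. This check meets $\Lambda(A)$, so it misses $\Lambda(B)$ and commutes with $O_B$. From $S_v\sigma S_v=\sigma$ we get $\operatorname{Tr}(\sigma PO_B)=0$ and $\operatorname{Tr}(\sigma P)=0$.
- Every check commutes with $P$. Then $P$ or $-P$ is a stabilizer, so $\sigma P=\pm\sigma$.

In both cases $\operatorname{Tr}(\sigma PO_B)=\operatorname{Tr}(\sigma P)\operatorname{Tr}(\sigma O_B)$. By linearity, the syndrome bits on $A$ are independent of those on $B$. So the graph is a dependency graph of order $K$.

*Marginals.* For $|A|\le K$, the Pauli expansion of $O_A$ is computed in time $2^{O(sK)}\mathrm{poly}(I)$. By the two cases above, each value $\operatorname{Tr}(\sigma P)\in\{0,\pm1\}$ is independent of $\sigma$ and is found by Gaussian elimination on the checks. This implements the oracle.

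Since $K=O_{k,d}(\log(n/\varepsilon))$, Theorem 1.3 gives the stated running time once $C$ is large enough. ∎

**Remark 5.1 (Repeated rounds).** After an ideal measurement with outcome $x$, the system is in a code state for the checks $(-1)^{x_v}S_v$. This code has the same distance, and the sampler does not need to know the code state. Hence $r$ rounds of noise and ideal syndrome measurement can be simulated in turn, with total error at most $r\varepsilon$.

## 6. Conclusions and Open Problems

Used as a linear system, the $2$-tree expansion determines conditional probabilities for typical outcomes even when these contain many rare events. This places peaked and locally peaked shallow circuits in classical polynomial time. Three questions remain.

- What is the right power of $D$ in Condition 1.2? For the standard strategy we prove tractability when $pD^4$ is small, while Appendix A gives evidence of hardness only when $pD$ is a large constant.
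- Can the exponent of $n$ in Theorem 1.4 be made independent of the depth?
- Does Theorem 1.5 extend to coherent faults inside the syndrome-extraction circuit? Can logical error rates, which may lie far below our sampling error, be estimated to relative accuracy?

## Appendix A. A Barrier to Larger Thresholds

The following reduction spreads each output qubit over a block. Encodings of this kind were used in [GESP07] to build universal resource states with little local entanglement.

Let $U$ be any circuit of depth $d_0$, and fix $m\ge1$. Append $m$ layers. In each layer, pair every current qubit with a fresh qubit in state $|0\rangle$ and apply $\sqrt{\mathrm{SWAP}}$. This gate fixes $|00\rangle$ and sends $|10\rangle$ to $\frac{1+i}2|10\rangle+\frac{1-i}2|01\rangle$.

Each output qubit of $U$ becomes a block of $2^m$ qubits. The state $|0\rangle$ is encoded as the zero string. The state $|1\rangle$ is encoded as a superposition of the strings of weight one, each with probability $2^{-m}$. Taking the OR of each block therefore turns a sample of the new circuit into a sample of $U$, without increasing the total variation error.

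The new circuit has depth $d=d_0+m$. Replacing each vertex of the dependency graph of $U$ by a clique on its block, and each edge by a complete bipartite graph, gives a dependency graph for the new state. Hence, for every $v$,
$$p_v\le2^{d_0-d},\qquad D+1\le4^{d_0}2^m,\qquad p_v(D+1)\le4^{d_0}.$$

A threshold $2^{-o(d)}$ in part 2 of Theorem 1.4 would thus give a polynomial-time sampler for circuits of every fixed depth $d_0$. The same follows if Theorem 1.3 held under a condition $p_vD\le c(D)$ with $c(D)\to\infty$. Under the conjectures of [BHS+18], no such sampler exists once $d_0$ is a sufficiently large constant.
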